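\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\Zz{{\mathbb Z}}
\def\Rr{{\mathbb R}}
\def\Cc{{\mathbb C}}
\def\Geo{{\mathcal G}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Rigid geometric structures invariant under geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geodesic flow of a closed negatively curved manifold of dimension at least three is shown to preserve a smooth rigid geometric structure only if the manifold is locally symmetric. No pinching and no regularity of the Anosov splitting are assumed. We also prove that a rigid structure invariant under any volume preserving Anosov flow or diffeomorphism is locally homogeneous on the whole manifold.
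\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of negative sectional curvature and dimension $n\ge3$, with unit tangent bundle
\begin{equation}\label{fib}
S^{n-1}\to SM\to M .
\end{equation}
The geodesic flow $\varphi_t$ on $SM$ preserves the contact form $\alpha$ and the Anosov splitting
\begin{equation}\label{split}
\ker\alpha=E^s\oplus E^u ,
\end{equation}
which in general is only H\"older continuous. Throughout, smooth means $C^\infty$. If $M$ is locally symmetric, the splitting is smooth, and the flow preserves the smooth pseudo-Riemannian metric
\begin{equation}\label{metric}
\alpha\otimes\alpha+d\alpha(\,\cdot\,,P\,\cdot\,),\qquad P|_{E^u}=1,\quad P|_{E^s}=-1 .
\end{equation}

Pseudo-Riemannian metrics and affine connections are examples of rigid geometric structures in the sense of Gromov \cite{Gr}. In the classification programme of \cite{Gr} and \cite{DG}, Anosov systems which preserve such a structure are expected to be of algebraic origin. We settle this problem for the geodesic flows above.

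The answer has been known when the splitting (\ref{split}) is assumed to be smooth. Ghys \cite{Gh} treated surfaces, and Kanai \cite{Ka} treated sufficiently pinched manifolds. Further cases were obtained in \cite{FK} and \cite{Fe}. Benoist, Foulon and Labourie \cite{BFL} then classified all contact Anosov flows with smooth splitting. Together with \cite{BCG}, their theorem shows that $M$ is locally symmetric. The related classifications in \cite{BL} and \cite{Fa} also assume a smooth splitting. (Another criterion for local symmetry, Katok's entropy conjecture, is the subject of the recent preprint \cite{OA}. We do not use it.)

Without the smoothness assumption there are two difficulties.
\begin{enumerate}
\item Gromov's theory provides a homogeneous model only on an open dense set.
\item The model need not carry any invariant Lagrangian distribution, and if it carries one, this need not be $E^s$ or $E^u$.
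\end{enumerate}
We remove the first difficulty for all volume preserving Anosov systems. For the second, we use the boundary at infinity to deal with models which have an invariant coisotropic fibration, and the reversal of geodesics to exclude models of Heisenberg type.

The remaining models are pseudo-K\"ahler, and for them we take from \v Cadek and Crabb \cite{CC} the viewpoint of $G$-structures on spheres. To decide whether the tangent bundle of a sphere can be induced through a given representation, they write the representation as a polynomial in exterior powers and read off a divisibility condition from its effect on stable bundles. Our Chern class computation resembles this step. Here the sphere is the fibre of (\ref{fib}) and the representation is the isotropy representation of the model. The exceptional reduction $SU(3)\subset SO(6)$ of \cite{Le} and \cite{CC} reappears when $n=7$. Restricting an invariant structure to a fibre of (\ref{fib}) goes back to Brin and Gromov \cite{BG}; see \cite{CLMS} and \cite{ZZ} for recent work on frame flows.

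Section 2 contains the statements. In Section 3 we study invariant open sets and invariant foliations, and in Section 4 we prove the theorems. One lemma on bundles over spheres is left to Section 5. An appendix proves two facts of a standard nature and comments on more general flows.

\section{Main results}

We begin with the definitions and with the two theorems on which we rely.

A {\em geometric structure} $\sigma$ of order $r$ on a manifold $N$ is a smooth equivariant map from the bundle of $r$-frames of $N$ to a smooth real algebraic variety on which the group of $r$-jets acts algebraically. It is {\em rigid} if there is $k\ge r$ with the following property: for every $x\in N$, a $(k+1)$-jet of a diffeomorphism which fixes $x$ and preserves the $(k+1-r)$-jet of $\sigma$ at $x$ is determined by its $k$-jet. A rigid structure remains rigid when tensor fields are adjoined to it. A {\em Killing field} is a vector field whose local flow preserves $\sigma$.

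We quote the following results.

\begin{enumerate}
\item[(I)] (Gromov \cite{Gr}; see also \cite{Be}.) If the automorphism group of a rigid structure on $N$ has a dense orbit, then at every point of some open dense subset of $N$ the germs of Killing fields span the tangent space.
\item[(II)] (\cite{BFL} and \cite{BCG}.) If $M$ is closed and negatively curved, $\dim M\ge3$, and the bundles $E^s$ and $E^u$ are smooth, then $M$ is locally symmetric.
\end{enumerate}

\begin{thm}\label{main}
Let $M$ be a closed connected Riemannian manifold of negative sectional curvature and dimension $n\ge3$. The geodesic flow of $M$ preserves a rigid geometric structure on $SM$ if and only if $M$ is locally symmetric.
\end{thm}

Since $\dim SM\ge5$, all the structures in the next statement are rigid, and (\ref{metric}) determines one of each kind.

\begin{cor}
For $M$ as in Theorem {\rm\ref{main}}, each of the following conditions is equivalent to local symmetry.
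\begin{enumerate}
\item[(A)] The geodesic flow preserves a smooth pseudo-Riemannian metric on $SM$.
\item[(B)] It preserves a smooth affine connection on $SM$.
\item[(C)] It preserves a smooth projective structure, or a smooth conformal structure of some signature, on $SM$.
\end{enumerate}
\end{cor}

The first step of the proof holds much more generally. It says that the open dense set in (I) is everything.

\begin{thm}\label{homog}
Suppose that a smooth Anosov flow or Anosov diffeomorphism of a closed connected manifold $N$ preserves a smooth volume form and a rigid geometric structure. Then the Killing fields of the lifted structure on the universal cover $\widetilde N$ form a finite-dimensional Lie algebra which spans the tangent space at every point of $\widetilde N$.
\end{thm}

\begin{remark}
For analytic structures, local Killing fields always extend to the universal cover (\cite{No}, \cite{Am}, \cite{Gr}). In Theorem \ref{homog} hyperbolicity takes the place of analyticity. Homogeneity on the whole manifold was obtained in \cite{BFL} and \cite{BL} with the help of a smooth splitting.
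\end{remark}

\section{Auxiliary results}

We use the following standard properties of a volume preserving Anosov flow on a closed connected manifold $N$; see \cite{FH}. The flow is ergodic, and its periodic orbits are dense. The weak stable and the weak unstable manifold of each periodic orbit are dense. Finally, there is a constant $C$ such that any two sufficiently close points $x$, $y$ are joined by a path of length at most $C\,d(x,y)$ which runs first in the weak stable manifold of $x$ and then in the weak unstable manifold of $y$. The corresponding statements hold for diffeomorphisms.

\begin{lemma}\label{extend}
Let $O\subset N$ be a non-empty open set which is invariant under a volume preserving Anosov flow or diffeomorphism.
\begin{enumerate}
\item[(i)] The preimage $\widetilde O$ of $O$ in $\widetilde N$ is dense and connected.
\item[(ii)] Let $V$ be a vector bundle with a smooth connection over $N$. Every parallel subbundle of $V|_O$ extends to a smooth parallel subbundle of $V$.
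\end{enumerate}
\end{lemma}

\begin{proof}
By ergodicity $O$ has full measure. Choose a periodic orbit in $O$, and let $D^s$ and $D^u$ be its weak stable and weak unstable manifolds. They are dense, and they lie in $O$ because $O$ is open and invariant. Hence close points $x\in D^s$ and $y\in D^u$ are joined {\em inside} $O$ by a path of length at most $C\,d(x,y)$.

Any two close points of $O$ can be approximated by such $x$ and $y$. So there is $\varepsilon>0$ such that points of $\widetilde O$ at distance less than $\varepsilon$ lie in the same component. Since $\widetilde O$ is dense in a connected manifold, (i) follows.

Regard the subbundle in (ii) as a section $s$ over $O$ of a Grassmann bundle of $V$. In local trivializations, parallelism is an equation
\begin{equation}\label{ode}
ds=F(x,s),
\end{equation}
where $F$ is smooth on the whole Grassmann bundle. This bundle is compact, so $ds$ is bounded on $O$. Integration along the paths above gives
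$d(s(x),s(y))\le C'd(x,y)$ for close $x\in D^s$ and $y\in D^u$. By continuity the same holds for all close $x,y\in O$.

Thus $s$ extends to a Lipschitz section over $N$. It satisfies (\ref{ode}) almost everywhere, and hence in the sense of distributions. The right-hand side is continuous, so $s$ is $C^1$ and (\ref{ode}) holds everywhere. By induction $s$ is smooth.
\end{proof}

For the rest of this section let $M=\widetilde M/\Gamma$ be as in Theorem \ref{main}, and let $\partial$ be the boundary at infinity of $\widetilde M$. We write $v^-,v^+\in\partial$ for the endpoints of the geodesic with initial vector $v\in S\widetilde M$.

The space $\Geo=S\wid\!\!\!\phantom{M}\widetilde M/\Rr$ of oriented geodesics is a connected manifold with a symplectic form $\omega$ induced by $d\alpha$. The map $v\mapsto(v^-,v^+)$ identifies it topologically with the complement of the diagonal in $\partial\times\partial$. Flow-invariant subbundles of $\ker\alpha$ correspond to $\Gamma$-invariant subbundles of $T\Geo$, and we use the same letters for both. In particular, $E^s$ and $E^u$ are Lagrangian. The axes of the non-trivial elements $\gamma\in\Gamma$ are dense in $\Geo$, and each is a hyperbolic fixed point of its $\gamma$. Reversal of orientation is an involution $\iota$ of $\Geo$ which commutes with $\Gamma$ and satisfies $\iota^*\omega=-\omega$.

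\begin{lemma}\label{sphere}
\begin{enumerate}
\item[(i)] A continuous $\Gamma$-invariant subbundle $V\subset T\Geo$ is the direct sum of the subbundles $V^s=V\cap E^s$ and $V^u=V\cap E^u$.
\item[(ii)] A continuous $\Gamma$-invariant endomorphism of $T\Geo$ preserves $E^s$ and $E^u$.
\item[(iii)] Let $S\subset\Geo$ be the $(n-1)$-sphere of geodesics through a point of $\widetilde M$. Then $E^s|_S\cong TS$.
\end{enumerate}
\end{lemma}

\begin{proof}
At the axis of $\gamma$, the projection of $T\Geo$ onto $E^s$ is a polynomial in $d\gamma$. So there it preserves $V$ and commutes with the endomorphism. By density it does so everywhere, which proves (i) and (ii). For (iii), note that $TS$ is complementary to $E^u$, because a non-zero unstable Jacobi field has no zeros.
\end{proof}

Fix a base point, and let $b_\xi$ be the Busemann function of $\xi\in\partial$ which vanishes there. For a unit vector $v$ with foot point $x$ put $h^\pm(v)=b_{v^\pm}(x)$. The strong stable leaves $W^s$ in $S\widetilde M$ are the fibres of $(v^+,h^+)$, and the strong unstable leaves $W^u$ are the fibres of $(v^-,h^-)$. The map $w\mapsto w^-$ is a homeomorphism from $W^s(v)$ onto $\partial\setminus\{v^+\}$. Moreover,
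\begin{equation}\label{gromov}
h^+(v)+h^-(v)=-\beta(v^-,v^+),
\end{equation}
where $\beta$ is twice the Gromov product. It is continuous off the diagonal of $\partial\times\partial$ and tends to $+\infty$ at the diagonal.

The next proof rests on the link between the contact structure and the cross ratio at infinity (compare \cite{Ot}).

\begin{prop}\label{isotropic}
Let $I\subset T\Geo$ be a smooth, $\Gamma$-invariant, integrable and isotropic subbundle. Then $I\subset E^s$ or $I\subset E^u$.
\end{prop}

\begin{proof}
Suppose that $I^s$ and $I^u$ are both non-zero. Lift $I$ to a subbundle of $\ker\alpha$ over $S\widetilde M$. Since $d\alpha$ vanishes on $I$, the lift is integrable. On each strong stable leaf, $I^s$ is the intersection of $I$ with the tangent bundle of the leaf and has constant rank, so it is smooth and integrable there. We denote its leaves by $L^s(x)\subset W^s(x)$, and define $L^u(x)\subset W^u(x)$ in the same way. The flow permutes the leaves of each kind.

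Give $SM$ a metric in which $\varphi_t$ contracts $E^s$, and $\varphi_{-t}$ contracts $E^u$, for all $t>0$. The fields $I^s$ and $I^u$ are uniformly continuous. So there is $\varepsilon>0$ such that the intrinsic balls of radius $2\varepsilon$ in their leaves are $C^1$-close to flat discs.

We first show that the relation $y\in L^u(x)$ is closed in $S\widetilde M\times S\widetilde M$. Let $d$ be the intrinsic distance in $W^u$ and $\delta$ the intrinsic distance in $L^u$. By the choice of $\varepsilon$, the inequality $\delta\le2\varepsilon$ implies $\delta\le2d$. Suppose that $y\in L^u(x)$ and $d(x,y)\le\varepsilon/2$. The function $t\mapsto\delta(\varphi_{-t}x,\varphi_{-t}y)$ is continuous for $t\ge0$, tends to $0$, and takes no value in $(\varepsilon,2\varepsilon]$. Hence $\delta(x,y)\le\varepsilon$.

Now let $x_j\to x$ and $y_j\to y$ with $y_j\in L^u(x_j)$. Then $y\in W^u(x)$. After flowing backwards for a fixed time we may assume that $d(x_j,y_j)\le\varepsilon/2$ for large $j$. So $x_j$ and $y_j$ are joined by paths of bounded length tangent to $I^u$. A limit of these paths shows that $y\in L^u(x)$. The same argument applies to $L^s$.

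Choose $v_1$, and choose $v_2\in L^u(v_1)$ different from $v_1$. The points $\xi_i=v_i^+$ are distinct. Put
$$
A=\{(x,y)\in L^s(v_1)\times L^s(v_2)\mid y\in L^u(x)\}.
$$
This set is closed and contains $(v_1,v_2)$. For $(x,y)\in A$ we have $x^-=y^-$ and $h^-(x)=h^-(y)$. So (\ref{gromov}) gives
$$
\beta(x^-,\xi_1)-\beta(x^-,\xi_2)=h^+(v_2)-h^+(v_1).
$$
It follows that $x^-$ stays in a compact subset of $\partial\setminus\{\xi_1,\xi_2\}$. Hence $A$ is compact, and its first projection $A_1$ is a compact subset of $W^s(v_1)$.

On the other hand, $A_1$ is open in $L^s(v_1)$. Indeed, let $(x,y)\in A$. After flowing backwards we may assume that $x$ and $y$ are very close in their common leaf of $I$. For $x'\in L^s(x)$ near $x$, the $\varepsilon$-balls in $L^u(x')$ and $L^s(y)$ are nearly flat discs of complementary dimensions in that leaf. They are uniformly transverse and have close centres, so they intersect. Thus $x'\in A_1$.

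Consequently $L^s(v_1)=A_1$ is bounded in $W^s(v_1)$. Its images under $\varphi_t$ are then leaves whose diameters tend to $0$. This is impossible, since each leaf contains a nearly flat disc of radius $\varepsilon$.
\end{proof}

The second half of the following proof is close in spirit to the non-existence of invariant foliations of $\partial$ (\cite{Ha}, \cite{Fo}).

\begin{prop}\label{coisotropic}
Let $Y$ be a manifold with an action of $\Gamma$, and let $\pi:\Geo\to Y$ be a non-constant smooth equivariant map of constant rank. If $F=\ker d\pi$ is coisotropic, then $F=E^s$ or $F=E^u$, and $M$ is locally symmetric.
\end{prop}

\begin{proof}
The $\omega$-orthogonal $F^\perp$ is the characteristic distribution of the fibres of $\pi$, so it is integrable and isotropic. By Proposition \ref{isotropic} we may assume that $F^\perp\subset E^s$, after composing $\pi$ with $\iota$ if necessary. Then $F\supset E^s$. So $\pi(v)=q(v^+)$ for a continuous equivariant map $q:\partial\to Y$.

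Suppose that $F\ne E^s$. Then the restriction of $\pi$ to each unstable leaf has constant rank and fibres of positive dimension. So for every $\xi\in\partial$ there is $\eta\ne\xi$ with $q(\eta)=q(\xi)$. Take for $\xi$ the endpoint of a forward orbit which is dense in $SM$. Any orbit asymptotic to it is also dense, so $\Gamma\cdot(\eta,\xi)$ is dense in $\partial\times\partial$. It follows that $q$ is constant, a contradiction.

Hence $E^s=F$ is smooth, and so is $E^u=\iota_*E^s$. Now apply (II).
\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem~{\rm\ref{homog}}]
We treat a flow $\varphi_t$ with generator $X$. For a diffeomorphism, one omits $X$ and uses a lift of a power of the map in place of the map $f$ below. Let $\nu$ be the volume form and put $d=\dim N$.

By Lemma \ref{jets} in the Appendix, the $k$-jets of local Killing fields are parallel for a smooth connection on $J^kTN$. In particular, the Killing fields on a connected manifold form a space of finite dimension. To prove that they span, we may adjoin $\nu$ and $X$ to the structure. Then $X$ is a Killing field which commutes with all the others.

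The dimension of the space of germs of Killing fields at a point is bounded and lower semicontinuous. The set where it is maximal is open and invariant, hence dense. By (I), the germs span the tangent space on a non-empty open invariant subset $O$ of this set. Over $O$ their $k$-jets form a parallel subbundle of $J^kTN$ on which the connection is flat. By Lemma \ref{extend} this subbundle extends to $N$, and the extension is flat by continuity. Its pullback to $\widetilde N$ is therefore spanned by global parallel sections. The vector field underlying such a section is Killing on $\widetilde O$, and hence everywhere. So the Lie algebra $\fr g$ of Killing fields on $\widetilde N$ spans the tangent space at each point of $\widetilde O$.

Let $G$ be the connected Lie group generated by $\exp(\ad\fr g)$. Define
$$
\Lambda:\widetilde N\to\textstyle\bigwedge^d\fr g^*,\qquad
\Lambda(x)(Z_1,\dots,Z_d)=\nu(Z_1(x),\dots,Z_d(x)).
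$$
We must show that $\Lambda$ has no zeros. Since $\fr g$ preserves $\nu$, the map $\Lambda$ intertwines the local flows of $\fr g$ with the action of $G$. As $\widetilde O$ is connected, $\Lambda(\widetilde O)$ lies in a single non-zero $G$-orbit.

Let $p\in\widetilde O$ lie over a periodic point of period $T$, so that $\varphi_T(p)=\gamma p$ for a deck transformation $\gamma$. The map $f=\gamma^{-1}\varphi_T$ fixes $p$ and induces an automorphism $a$ of $\fr g$. Let $\fr g^0$ be the sum of the generalized eigenspaces of $a$ for the eigenvalues of modulus $1$. Evaluation at $p$ intertwines $a$ with $df_p$. By the Anosov property it therefore maps $\fr g^0$ into $\Rr X(p)$. Since $X$ is central, $\fr g^0$ annihilates $\Lambda(p)$.

By Proposition \ref{closed} in the Appendix, the orbit $G\cdot\Lambda(p)$ is closed. It contains $\Lambda(\widetilde O)$, so it contains $\Lambda(\widetilde N)$. It does not contain $0$, and the proof is complete.
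\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
One implication is given by (\ref{metric}). Suppose, conversely, that the geodesic flow preserves a rigid structure. Adjoin $\alpha$ to it and apply Theorem \ref{homog}, noting that $S\widetilde M$ is simply connected because $n\ge3$.

A Killing field $Z$ preserves $\alpha$. So the function $\alpha(Z)$ descends to $\Geo$, and $Z$ projects to its Hamiltonian vector field. In this way we obtain a finite-dimensional Lie algebra
$$
\fr g\subset C^\infty(\Geo)
$$
under the Poisson bracket. It is $\Gamma$-invariant, it contains the constants $\Rr$, and its Hamiltonian fields span $T\Geo$ at {\em every} point. The last property implies that a map on $\Geo$ which is equivariant under the local flows of $\fr g$ has constant rank. We examine the possibilities for $\fr g$ in turn.

\medskip
\noindent{\bf A.} Suppose that $\fr g/\Rr$ is not semisimple. Let $\fr a\subset\fr g$ be the preimage of the last non-zero term in the derived series of its radical. Then $\{\fr a,\fr a\}\subset\Rr$. Both $\fr a$ and its centre $\fr c$ are $\Gamma$-invariant ideals of $\fr g$.

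\medskip
\noindent{\bf A1.} Let $\fr c\ne\Rr$. The evaluation map $\pi:\Geo\to\fr c^*$ is non-constant and equivariant under $\Gamma$ and $\fr g$. Its components Poisson commute, so its fibres are coisotropic. By Proposition \ref{coisotropic}, $M$ is locally symmetric.

\medskip
\noindent{\bf A2.} Let $\fr c=\Rr$. Then the bracket is a non-degenerate form on $\fr a/\Rr$. So $f\mapsto df_p$ embeds $\fr a/\Rr$ in $T_p^*\Geo$ for each $p$.

Let $p$ be the axis of $\gamma\in\Gamma$. Since $d\gamma_p$ is hyperbolic, $\gamma$ does not have the eigenvalue $1$ on $\fr a/\Rr$. But $\gamma$ fixes both $p$ and $\iota p$, so the linear form $f\mapsto f(p)-f(\iota p)$ on $\fr a/\Rr$ is $\gamma$-invariant. It is therefore zero. Axes are dense, so $f\circ\iota=f$ for all $f\in\fr a$. As $\iota^*\omega=-\omega$, we obtain
$$
\{f,g\}\circ\iota=-\{f,g\}\qquad\text{for } f,g\in\fr a .
$$
These brackets are constants, so they vanish. This contradicts non-degeneracy, and the case does not occur.

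\medskip
\noindent{\bf B.} Suppose that $\fr g/\Rr$ is semisimple. Then $\fr g=\Rr\oplus\fr s$, where $\fr s=\{\fr g,\fr g\}$ is semisimple. Replacing $M$ by a finite cover, we may assume that $\Gamma$ acts on $\fr s$ by inner automorphisms.

Identify $\fr s^*$ with $\fr s$ by the Killing form $B$. Evaluation gives an equivariant map $\mu:\Geo\to\fr s$ whose image lies in one adjoint orbit. The component of $\mu(p)$ in each simple factor is non-zero, since otherwise all the functions in that factor would vanish. Let $\fr l(p)$ be the centralizer of $\mu(p)$. The Hamiltonian fields identify
\begin{equation}\label{kks}
T_p\Geo=\fr s/\fr l(p),\qquad\text{with}\quad \omega(Y,Z)=\pm B(\mu(p),[Y,Z]).
\end{equation}

Let $p$ be the axis of $\gamma$. By hyperbolicity, $\fr l(p)$ contains the generalized eigenspaces of $\gamma$ in $\fr s$ for the eigenvalues of modulus $1$. Their sum is the centralizer of the hyperbolic Jordan component of $\gamma$, and so it contains a Cartan subalgebra. Hence $\mu(p)$ is semisimple, for this $p$ and thus for all $p$. Write $\mu=\mu_h+\mu_e$, where the two parts commute, $\ad\mu_h$ has real eigenvalues and $\ad\mu_e$ has imaginary eigenvalues.

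\medskip
\noindent{\bf B1.} Suppose that $\mu_h\ne0$, or that $\fr s$ has a complex simple factor. If $\mu_h\ne0$, put $h=\mu_h$. Otherwise put $h=i\mu_1$, where $\mu_1$ is the component of $\mu$ in a complex factor. In both cases $h(p)$ is non-zero, depends equivariantly on $\mu(p)$ and commutes with $\fr l(p)$, and $\ad h(p)$ is diagonalizable over $\Rr$.

Let $\fr q(p)$ be the sum of the non-negative eigenspaces of $\ad h(p)$, and $\fr u(p)$ the sum of the positive ones. Then $\pi(p)=\fr q(p)$ defines an equivariant map from $\Geo$ to a Grassmannian of $\fr s$. The proper parabolic subalgebra $\fr q(p)$ is its own normalizer, so $\ker d\pi_p=\fr q(p)/\fr l(p)$. We have $B(\mu,[\fr q,\fr u])\subset B(\mu,\fr u)=0$, and $\dim\fr u$ is the codimension of $\fr q$. So by (\ref{kks}) the $\omega$-orthogonal of $\ker d\pi_p$ is the image of $\fr u(p)$. Since $\fr u\subset\fr q$, the kernel is coisotropic. By Proposition \ref{coisotropic}, $M$ is locally symmetric.

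\medskip
\noindent{\bf B2.} It remains to exclude the case in which $\mu=\mu_e$ and every simple factor of $\fr s$ has simple complexification.

Decompose $\fr s/\fr l(p)$ according to the simple factors of $\fr s$ and the eigenvalues $-c^2$, $c>0$, of $(\ad\mu(p))^2$. This gives an $\omega$-orthogonal decomposition
$$
T\Geo=V_1\oplus\dots\oplus V_l
$$
into smooth $\Gamma$-invariant subbundles. On each of them $J=c^{-1}\ad\mu$ is an invariant complex structure which preserves $\omega$. By Lemma \ref{sphere}, $V_j=V_j^s\oplus V_j^u$, and both summands are complex. They are also isotropic, so each has half the dimension of $V_j$.

Restrict to the sphere $S$ of Lemma \ref{sphere}. Then
$$
TS\cong V_1^s\oplus\dots\oplus V_l^s
$$
is a sum of non-zero complex bundles. So $n-1=2m$, and $m=1$ or $3$ by \cite{BS}. If $l>1$, the Euler class of every summand would lie in a trivial group, whereas $e(TS)\ne0$. Hence $l=1$. This means that $\fr s_\Cc$ is simple and that $\ad\mu(p)$ has just the three eigenvalues $0$ and $\pm ic$.

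Let $\pi(p)\subset\fr s_\Cc$ be the sum of the eigenspaces for $0$ and $-ic$. It is a parabolic subalgebra with abelian nilradical. Its conjugacy class $Y$ is an irreducible Hermitian symmetric space of compact type, with tangent space $\fr s_\Cc/\pi(p)$ at $\pi(p)$. Therefore $\dim_\Cc Y=2m$ and
$$
\pi^*TY\cong(T\Geo,J)=E^s\oplus E^u .
$$
The form $\omega$ identifies $E^u$ with the real dual of $E^s$, and a Hermitian metric identifies $E^s$ with the same dual. Both identifications carry $J$ to minus its transpose. So $E^u\cong E^s$ as complex bundles, and
$$
\langle c_m(\pi^*TY),[S]\rangle=2\langle c_m(E^s),[S]\rangle=\pm4 .
$$
This contradicts the following lemma, which is proved in the next section.

\begin{lemma}\label{chern}
Let $m=1$ or $3$, and let $Y$ be an irreducible Hermitian symmetric space of compact type and complex dimension $2m$. Then for every map $\pi:S^{2m}\to Y$,
$$
\langle c_m(\pi^*TY),[S^{2m}]\rangle\ne\pm4 .
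$$
\end{lemma}

Thus one of the cases {\bf A1} and {\bf B1} holds, and $M$ is locally symmetric.
\end{proof}

\section{Exterior powers over spheres}

We write $\lambda^2$ for the exterior square. For a virtual complex bundle $A$ over $S^{2m}$, let $c(A)\in\Zz$ be its $m$-th Chern number. It is a fixed non-zero multiple of the top component of the Chern character. So $c$ is additive, and
\begin{align}
c(A\otimes A')&=\rk(A)\,c(A')+\rk(A')\,c(A),\label{tensor}\\
c(A^*)&=(-1)^m c(A),\label{dual}\\
c(\lambda^2A)&=(\rk A-2^{m-1})\,c(A).\label{ext}
\end{align}
The last formula follows from $2\lambda^2A=A\otimes A-\psi^2A$, since the Adams operation $\psi^2$ multiplies $c$ by $2^m$. Moreover, $c(A)=0$ for an actual bundle of rank less than $m$.

\begin{proof}[Proof of Lemma~{\rm\ref{chern}}]
The irreducible Hermitian symmetric spaces of compact type are listed in \cite[Chapter X]{He}. With their complex dimensions, they are: the Grassmannians of $p$-planes in $\Cc^{p+q}$ ($pq$); the quadrics $Q^k$ for $k\ge3$ ($k$); the spaces $SO(2k)/U(k)$ ($k(k-1)/2$) and $Sp(k)/U(k)$ ($k(k+1)/2$); and two exceptional spaces ($16$ and $27$).

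In dimension $2$ there is only $\Cc P^2$. In dimension $6$ there are $\Cc P^6$, the Grassmannian of $2$-planes in $\Cc^5$, the quadric $Q^6\cong SO(8)/U(4)$, and $Sp(3)/U(3)$. In each case let $A$ be the pullback to $S^{2m}$ of the tautological bundle. For the quadric this means the tautological line bundle of $\Cc P^7$.

\smallskip
\noindent{\em Case (a).}\quad For a Grassmannian in $\Cc^r$ we have $\pi^*TY=rA^*-A^*\otimes A$ in $K$-theory. Since $m$ is odd, (\ref{tensor}) and (\ref{dual}) give $c(\pi^*TY)=-r\,c(A)$. For $\Cc P^2$ this is divisible by $3$. In the two cases with $m=3$ it is zero, because $\rk A\le2$.

\smallskip
\noindent{\em Case (b).}\quad For the quadric we have $\pi^*TY=A^*\otimes(8-A-A^*)$. Here $c(A)=0$, and so $c(\pi^*TY)=0$.

\smallskip
\noindent{\em Case (c).}\quad For $Sp(3)/U(3)$ the bundle $A$ has rank $3$, and $\pi^*TY$ is the symmetric square $A^*\otimes A^*-\lambda^2A^*$. By (\ref{tensor}) and (\ref{ext}),
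$$
c(\pi^*TY)=6\,c(A^*)-(3-4)\,c(A^*)=7\,c(A^*).
$$

In no case is the value $\pm4$.
\end{proof}

\section{Appendix}

Here we prove the two facts used for Theorem \ref{homog}. The first is the usual prolongation of an equation of finite type. What matters for us is that the connection is smooth even at points where the dimension of the space of Killing germs jumps.

\begin{lemma}\label{jets}
Let $\sigma$ be a rigid geometric structure on $N$, with $k$ as in the definition. There is a smooth connection on $J^kTN$ for which the $k$-jet of every local Killing field is parallel.
\end{lemma}

\begin{proof}
The Lie derivative $Z\mapsto L_Z\sigma$ is a linear differential operator of order $r$ with values in a vector bundle. Its prolongation of order $k+1-r$ is a smooth bundle map $D$ on $J^{k+1}TN$ which annihilates the jets of Killing fields.

Let $K$ be the kernel of $J^{k+1}TN\to J^kTN$. An element of $K_x\cap\ker D$ generates a one-parameter group of $(k+1)$-jets which preserve the jet of $\sigma$ at $x$ and have trivial $k$-jet. By rigidity the element is zero. So $D|_K$ is injective on each fibre, and it has a smooth left inverse $D'$.

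The kernel of $D'D$ is a smooth complement of $K$ which contains the jets of all Killing fields. It defines a splitting
$$
J^kTN\to J^{k+1}TN\subset J^1(J^kTN),
$$
that is, a connection with the required property.
\end{proof}

The second fact adapts the classical argument that semisimple conjugacy classes are closed \cite{St}. The Lie algebra need not be reductive or algebraic.

\begin{prop}\label{closed}
Let $a$ be an automorphism of a finite-dimensional real Lie algebra $\fr g$. Write $\fr g=\fr g^-\oplus\fr g^0\oplus\fr g^+$ according to whether the eigenvalues of $a$ have modulus less than, equal to or greater than $1$. Let $G$ be the connected group generated by $\exp(\ad\fr g)$. If $\ell\in\bigwedge^d\fr g^*$ is annihilated by $\fr g^0$, then the orbit $G\ell$ is closed.
\end{prop}

\begin{proof}
Let $\Delta$ be the derivation which acts by $\log|z|$ on the generalized $z$-eigenspace of $a$. Every derivation maps the radical $\fr r$ into the nilradical $\fr n$. Hence $\fr r\subset\fr g^0+\fr n$. Put
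$$
\fr u=\fr g^++\fr n,\qquad \fr p=\fr g^0+\fr u .
$$
Then $\fr p$ is a subalgebra which contains $\fr r$, and $\fr u$ is an ideal of $\fr p$. Let $P$ and $U$ be the corresponding connected subgroups of $G$. Since $\fr g^0$ annihilates $\ell$, we have $P\ell=U\ell$.

On the quotients of the filtration of $\fr g$ by $\fr n$ and its lower central series, $\fr n$ acts trivially and $\fr g^+$ acts nilpotently. So $U$ is unipotent. Orbits of unipotent linear groups are closed \cite{Ro}, and hence $P\ell$ is closed.

Let $\fr s$ be a Levi subalgebra. On $\fr g/\fr r\cong\fr s$ the derivation $\Delta$ is inner, and $\fr p/\fr r$ is the sum of its non-negative eigenspaces. So $\fr p\cap\fr s$ is parabolic in $\fr s$. The connected subgroup of $G$ belonging to $\fr s$ is linear, and so it has finite centre. Its Iwasawa decomposition gives a compact subgroup $C$ with $G=CP$. Thus $G\ell=C\cdot P\ell$ is closed.
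\end{proof}

\begin{remark}
Theorem \ref{homog} gives a global homogeneous model for any contact Anosov flow on a closed manifold which preserves a rigid structure. We have not proved that all such flows are algebraic. Three features of geodesic flows were used: the boundary at infinity in Propositions \ref{isotropic} and \ref{coisotropic}, the involution $\iota$ in {\bf A2}, and the sphere $S$ in {\bf B2}. An extension of the method would need substitutes for all three.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Am} A.~M.~Amores, Vector fields of a finite type $G$-structure, J. Differential Geom. 14 (1979), 1--6.

\bibitem{Be} Y.~Benoist, Orbites des structures rigides (d'apr\`es M.~Gromov), in: Integrable systems and foliations, Progr. Math. 145, Birkh\"auser, 1997, 1--17.

\bibitem{BFL} Y.~Benoist, P.~Foulon and F.~Labourie, Flots d'Anosov \`a distributions stable et instable diff\'erentiables, J. Amer. Math. Soc. 5 (1992), 33--74.

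\bibitem{BL} Y.~Benoist and F.~Labourie, Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables, Invent. Math. 111 (1993), 285--308.

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{BS} A.~Borel and J.-P.~Serre, Groupes de Lie et puissances r\'eduites de Steenrod, Amer. J. Math. 75 (1953), 409--448.

\bibitem{BG} M.~Brin and M.~Gromov, On the ergodicity of frame flows, Invent. Math. 60 (1980), 1--7.

\bibitem{CC} M.~\v Cadek and M.~C.~Crabb, $G$-structures on spheres, Proc. London Math. Soc. (3) 93 (2006), 791--816; arXiv:math/0510149.

\bibitem{CLMS} M.~Ceki\'c, T.~Lefeuvre, A.~Moroianu and U.~Semmelmann, On the ergodicity of the frame flow on even-dimensional manifolds, arXiv:2111.14811.

\bibitem{DG} G.~D'Ambra and M.~Gromov, Lectures on transformation groups: geometry and dynamics, Surveys in Differential Geometry 1 (1991), 19--111.

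\bibitem{Fa} Y.~Fang, Geometric Anosov flows of dimension five with smooth distributions, J. Inst. Math. Jussieu 4 (2005), 333--362.

\bibitem{Fe} R.~Feres, Geodesic flows on manifolds of negative curvature with smooth horospheric foliations, Ergodic Theory Dynam. Systems 11 (1991), 653--686.

\bibitem{FK} R.~Feres and A.~Katok, Anosov flows with smooth foliations and rigidity of geodesic flows on three-dimensional manifolds of negative curvature, Ergodic Theory Dynam. Systems 10 (1990), 657--670.

\bibitem{FH} T.~Fisher and B.~Hasselblatt, Hyperbolic flows, European Mathematical Society, 2019.

\bibitem{Fo} P.~Foulon, Feuilletages des sph\`eres et dynamiques Nord-Sud, C. R. Acad. Sci. Paris S\'er. I Math. 318 (1994), 1041--1042.

\bibitem{Gh} \'E.~Ghys, Flots d'Anosov dont les feuilletages stables sont diff\'erentiables, Ann. Sci. \'Ecole Norm. Sup. (4) 20 (1987), 251--270.

\bibitem{Gr} M.~Gromov, Rigid transformations groups, in: G\'eom\'etrie diff\'erentielle (Paris, 1986), Travaux en Cours 33, Hermann, 1988, 65--139.

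\bibitem{Ha} U.~Hamenst\"adt, A geometric characterization of negatively curved locally symmetric spaces, J. Differential Geom. 34 (1991), 193--221.

\bibitem{He} S.~Helgason, Differential geometry, Lie groups, and symmetric spaces, Academic Press, 1978.

\bibitem{Ka} M.~Kanai, Geodesic flows of negatively curved manifolds with smooth stable and unstable foliations, Ergodic Theory Dynam. Systems 8 (1988), 215--239.

\bibitem{Le} P.~Leonard, $G$-structures on spheres, Trans. Amer. Math. Soc. 157 (1971), 311--327.

\bibitem{No} K.~Nomizu, On local and global existence of Killing vector fields, Ann. of Math. (2) 72 (1960), 105--120.

\bibitem{OA} OpenAI, Entropy equality and local symmetry in negative curvature, preprint, 2026, github.com/openai/math.

\bibitem{Ot} J.-P.~Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, Rev. Mat. Iberoamericana 8 (1992), 441--456.

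\bibitem{Ro} M.~Rosenlicht, On quotient varieties and the affine embedding of certain homogeneous spaces, Trans. Amer. Math. Soc. 101 (1961), 211--223.

\bibitem{St} R.~Steinberg, Conjugacy classes in algebraic groups, Lecture Notes in Math. 366, Springer, 1974.

\bibitem{ZZ} H.~Zhang and S.~Zhang, Pinching and tensorial rigidity for ergodicity of frame flows, arXiv:2608.09600.

\end{thebibliography}

\end{document}
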